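# Subgroups of the modular group and triangulations of every genus: uniform asymptotics and polynomial-time sampling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the asymptotic number of rooted triangulations with $2n$ faces and genus $g$, with relative error $o(1)$ uniformly over the whole range of $g$. We also give an exact uniform sampler whose running time is polynomial in $n$, uniformly in $g$. As a consequence, we count the finite-index subgroups of $\mathrm{PSL}_2(\mathbb Z)$ asymptotically by signature. We also sample, in polynomial time, finitely generated subgroups with a prescribed size and a prescribed topological type of quotient orbifold.

## 1. Introduction

Bassino, Nicaud and Weil [BNW] count and sample the finitely generated subgroups $H\le \mathrm{PSL}_2(\mathbb Z)$ of given size and isomorphism type. The size is the number of vertices of the Stallings graph, and it equals the index when the index is finite.

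The isomorphism type does not determine the genus. Suppose that the orbifold $H\backslash\mathbb H$ has genus $g$, has $h$ ends, and has $e_2$ and $e_3$ cone points of orders 2 and 3. We call $(g,h,e_2,e_3)$ the *topological type* of $H$; for finite index it is the classical signature. The isomorphism type records only $(e_2,e_3,2g+h-1)$.

Prescribing the genus leads to a basic problem about maps. Let $\tau(n,g)$ be the number of rooted triangulations of the oriented surface of genus $g$ with $2n$ faces, with loops and multiple edges allowed. These triangulations have $v=n+2-2g$ vertices. They correspond to the torsion-free subgroups of index $6n$ and genus $g$.

### Previous results

Goulden and Jackson [GJ] found a quadratic recurrence for $\tau(n,g)$. Asymptotic equivalents are known at the two ends of the range of $g$: for fixed $g$ (Gao [Ga]), and for $v$ near $\log n$ (Chmutov and Pittel [CP], following Gamburd).

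For $g/n\to\theta$, Budzinski and Louf [BL] proved
$$\tau(n,g)=n^{2g}e^{f(\theta)n+o(n)}$$
with $f$ explicit. Estimates for ratios of these numbers appear in [BCL, Lo]. Elvey Price, Fang, Louf and Wallner [EFLW] obtained bivariate equivalents for one-face maps, whose recurrence is linear. They state a conjectural formula for triangulations and pose this nonlinear case as the next problem [EFLW, §10.3].

Efficient exact samplers are known for planar maps [Sch], for one-face maps of any genus [CFF], and for triangulations of unrestricted genus (by random gluing). I know of no earlier polynomial-time sampler for triangulations with the genus as part of the input.

### New results

For $0<s<1$, put
$$t=\frac{2s(3-2s^2)}{3(1-s^2)},\qquad L=\log\frac{1+s}{1-s},\qquad \lambda=\frac{1-s^2}{4(3-2s^2)^{3/2}},$$
$$q=3-3s^2+2s^4,\qquad B=\frac{\sqrt3}{2\pi}\,s\sqrt{\frac{1-s^2}{q}},\qquad S=L-\frac{2s(3-2s^2)}{q}.$$
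Let $\Gamma^*(x)=\Gamma(x)/(\sqrt{2\pi}\,x^{x-1/2}e^{-x})$. Define the Painlevé I coefficients by $P_0=1$ and
$$P_g=\frac{25(g-1)^2-1}{48}P_{g-1}-\frac12\sum_{k=1}^{g-1}P_kP_{g-k},$$
and set
$$c_g=-\frac{\sqrt2\,(3/2)^{g/2}P_g}{\Gamma(\frac{5g-1}2)},\qquad \gamma_g=\frac{2\pi^{3/2}}{\sqrt{15}}\,c_g\,\bigl(120(2g-1)\bigr)^{g/2}e^{-(2g-1)/4}.$$
Both $\Gamma^*(x)$ and $\gamma_g$ tend to 1 at infinity.

**Theorem 1.** *For $1\le g\le (n+1)/2$, let $v=n+2-2g$. Let $s$ be the unique solution of $L/t=v/(n+1)$, and let $N=v/L$. As $n\to\infty$, uniformly in $g$,*
$$\tau(n,g)\sim\frac{\gamma_g}{\Gamma^*(N)\,\Gamma^*(v)}\cdot\frac{B}{(3n+2)\sqrt{2\pi NS}}\Bigl(\frac Ne\Bigr)^{2g-1}\lambda^{-n-1}.\tag{1}$$
*In particular, if $g/n$ stays in a compact subset of $(0,\frac12)$ and $s$ is instead defined by $L/t=1-2g/n$, then*
$$\tau(n,g)\sim\frac{B\,t^{3/2}}{3\lambda\sqrt{2\pi S}}\;n^{-5/2}\Bigl(\frac n{et}\Bigr)^{2g}\lambda^{-n}.\tag{2}$$

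For $n=6$ and $g=1,2,3$, the values of $\tau$ are $7048192$, $15663360$ and $6722816$. Their ratios to the right side of (1) are already about $0.97$, $1.00$ and $1.04$.

The conference paper [GK] announces an equivalent of the shape $(g!)^2\alpha(\theta)\beta(\theta)^n\gamma(\theta)^{2g}$, where $\theta=g/n$. That shape is incompatible with (2), since the polynomial factors differ by $n^{7/2}$. Nothing from [GK] is used here.

In the next two theorems, an *operation* is an arithmetic operation, a comparison or a uniform random draw on integers of $O(n\log n)$ bits (respectively $O(d\log d)$ bits).

**Theorem 2.** *After a precomputation of $O(n^7)$ operations, an exactly uniform rooted triangulation with $2n$ faces and any prescribed genus can be generated in $O(n^2)$ expected operations.*

**Theorem 3.** *After a precomputation of $O(d^7)$ operations, the finitely generated subgroups of $\mathrm{PSL}_2(\mathbb Z)$ of size $d$ and any prescribed topological type can be counted, and sampled exactly uniformly, in $O(d^2)$ expected operations.*

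*If $n=2g-2+h\ge1$, the finite-index subgroups of signature $(g,h,e_2,e_3)$ have index $d=6n+3e_2+4e_3$, and their number is*
$$\frac{d\,\tau(n,g)}{6n\,e_2!\,e_3!}\prod_{j=0}^{e_2+e_3-1}(6n+4j).\tag{3}$$
*Thus (1) gives its asymptotics as $n\to\infty$, uniformly over all signatures of positive genus.*

Genus zero is covered by the classical case $g=0$ of (5) below.

**Outline.** To prove Theorem 1, we weight the genus by $N^{-2g}$ and construct an approximate solution of the recurrence (§2). We match it with the true solution at sizes of order $N^{4/5}$, and a maximum principle carries the match to all larger sizes (§3). A local limit theorem then extracts the coefficients (§4). The idea of checking an approximate solution through a random walk is used for linear recurrences in [EFLW]. Sections 5 and 6 prove Theorems 2 and 3.

## 2. The recurrence and an approximate solution

Throughout, $c$ and $C$ denote positive absolute constants whose values may change from line to line.

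### 2.1 Quoted results

Put $r(m,g)=2(3m-1)\tau(m-1,g)$ for $m\ge2$. Set $r(0,0)=1$ and $r(1,0)=4$, and let all other values be zero. Write $\lambda_c=1/(12\sqrt3)$. We use three known results.

**(I)** [GJ] For $m\ge1$,
$$\frac{3m}{3m-1}\,r(m,g)=12(m-1)(3m-5)\,r(m-2,g-1)+6\sum_{i+j=m-1}\sum_{h=0}^g r(i,h)\,r(j,g-h).\tag{4}$$

**(II)** [Ga, BGR, GLM] For fixed $g\ge 0$,
$$r(m,g)\sim c_g\,m^{(5g-3)/2}\lambda_c^{-m}.\tag{5}$$
Here $c_g=6^{g/2}t_g/\sqrt8$, where $t_g$ is the usual map asymptotics constant. Moreover, by [Ka, GLM] (see also [GM, §1.4]),
$$-P_g\sim \frac{3^{1/4}}{2\pi^{3/2}}\Bigl(\frac{8\sqrt3}5\Bigr)^{1/2-2g}\Gamma(2g-\tfrac12).$$
By Stirling's formula this is equivalent to
$$c_g\sim\frac{\sqrt{15}}{2\pi^{3/2}}\Bigl(\frac e{240g}\Bigr)^{g/2},\tag{6}$$
that is, to $\gamma_g\to1$.

**(III)** [CP] A uniform oriented gluing of $2n$ triangles is connected with probability $1-O(1/n)$. Its number of vertices is within total variation distance $O(1/n)$ of the number of cycles of a uniform permutation of $6n$ points with the appropriate parity.

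For $N>0$, define
$$x_m=x_m(N)=\sum_g r(m,g)N^{-2g},\qquad u_m=r(m,0).$$
For $m\ge3$, recurrence (4) becomes
$$x_m=\alpha_m\sum_{1\le k\le (m+1)/2}\bigl(12\,\varepsilon_k\,x_{k-1}+\beta_m\mathbf 1_{k=2}\bigr)x_{m-k}.\tag{7}$$
Here $\alpha_m=1-\frac1{3m}$ and $\beta_m=12(m-1)(3m-5)/N^2$. The factor $\varepsilon_k$ is $\frac12$ if $k=(m+1)/2$, and 1 otherwise.

The power series $X(z)$ defined by $X^2=1+8zX^3$ and $X(0)=1$ satisfies
$$(1-12zX)X'=4X^2.\tag{8}$$
On coefficients, (8) is the case $g=0$ of (4). Hence $X=\sum u_mz^m$. Substitution in the algebraic equation gives $X(\lambda)=(3-2s^2)^{1/2}$.

### 2.2 Calculus

We regard all functions of $s$ as functions of $t\in(0,\infty)$, and primes now denote $d/dt$. Put
$$\ell=-\log\lambda,\qquad \ell_c=-\log\lambda_c,\qquad A=t-L,\qquad \Phi=t\ell-A,$$
$$D=36t^2\lambda^2=\frac{s^2}{3-2s^2}=1-\frac{2s}t .$$
Differentiation gives
$$t\frac d{dt}=\frac{s(1-s^2)(3-2s^2)}q\frac d{ds},\qquad t\ell'=A'=\frac{2s^4}q,\qquad \Phi'=\ell,\qquad S=tA'-A.\tag{9}$$
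The function $A'$ increases strictly from 0 to 1, and $A(0)=0$. So $S>0$, and $L/t$ decreases strictly from 1 to 0. This justifies the definition of $s$ in Theorem 1.

Since $15/8\le q\le3$, formulas (9) give, for all $t>0$,
$$t\ell'\asymp s^4,\qquad t^2\ell''=O(s^4),\qquad \ell-\ell_c\ge cs^4,\qquad t(\log B)',\ t^2(\log B)''=O(1).\tag{10}$$
Also $s\asymp\min(t,1)$. Thus $s$, $\lambda$ and $B$ change by a bounded factor when $t$ does.

As $t\to0$,
$$s\sim \frac t2,\qquad B\sim\frac t{4\pi},\qquad \Phi-t\ell_c\sim\frac{t^5}{480},\qquad A\sim\frac{t^5}{120},\qquad S\sim\frac{t^5}{30}.\tag{11}$$
As $t\to\infty$,
$$\ell=\log 6t+\frac1t+O(t^{-2}),\quad L=\log 6t+O(t^{-1}),\quad B\sim\frac1{2\pi\sqrt t},\quad S=L+O(1).\tag{12}$$
Finally, $tS'=t^2A''=O(s^5)=O(S)$ for all $t$.

For $k\ge1$, define
$$\pi_k=12u_{k-1}\lambda^k+D\,\mathbf 1_{k=2}.$$
Since $12\lambda X(\lambda)=1-D$, these numbers sum to 1. Let $\mu=\sum k\pi_k$ and $\mu_2=\sum k^2\pi_k$.

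**Lemma 4.** *We have $\mu=q/(s^2(3-2s^2))\asymp s^{-2}$, and*
$$\tfrac12\ell'\mu_2-\mu(\log B)'=\frac{1+8D}{3t}.$$

*Proof.* We have $\pi_k'=-k\ell'\pi_k+(2D/t)\mathbf 1_{k=2}$. Summing over $k$ gives $\mu=2D/(t\ell')$, which is the stated value. Summing with weight $k$ gives $\mu'=-\ell'\mu_2+4D/t$. The left side of the identity is therefore
$$2D/t-\mu\,\bigl(\log (B\sqrt\mu)\bigr)'.$$
Now $B^2\mu$ is a constant multiple of $(1-s^2)/(3-2s^2)$, so (9) gives $t(\log (B\sqrt\mu))'=-s^2/q$. It remains to note that $\mu s^2/q=(1+2D)/3$. ∎

### 2.3 The approximate solution

From now on $t=m/N$, and functions are evaluated at this point unless another argument is shown. Set
$$\psi_m=\frac BN\,e^{N\Phi}=\frac BN\,\lambda^{-m}e^{-NA},\qquad G_m=ms^4,\qquad \eta_m=m^{-2}s^{-6}\le G_m^{-2}.$$
For $1\le k\le(m+1)/2$, put
$$p_k=\alpha_m\bigl(12\varepsilon_ku_{k-1}+\beta_m\mathbf 1_{k=2}\bigr)\frac{\psi_{m-k}}{\psi_m}.$$

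**Lemma 5.** *Suppose that $N\ge1$ and that $G_m$ exceeds a suitable absolute constant. Then:*

* *(a) $p_k\le Ck^{-3/2}e^{-cks^4}$ and $\sum kp_k\ge cs^{-2}$.*
* *(b) $\sum p_k=1+O(\eta_m)$.*
* *(c) For $1\le i\le(m-1)/2$, we have $\psi_i\psi_{m-1-i}/\psi_m\le Cs^2m^{-2}\,i\,e^{-cis^4}$. The sum of these bounds over $i$ is $O(\eta_m)$.*

*Proof.* Let $\bar\lambda=\lambda(t/3)$. By (10), $\bar\lambda\le C\lambda$ and $\bar\lambda\le\lambda_ce^{-cs^4}$. For $k\le 2m/3$,
$$\frac{\psi_{m-k}}{\psi_m}=\frac{B(t-k/N)}{B(t)}\exp\Bigl(-\int_0^k\ell(t-y/N)\,dy\Bigr),$$
and hence
$$c\lambda^k\le\psi_{m-k}/\psi_m\le C\bar\lambda^k.\tag{13}$$

(a) The upper bound follows from (13) and from (5) with $g=0$. For the lower bound,
$$\sum kp_k\ge c\sum_{k\le m/2}k\pi_k\ge c\bigl(\mu-Cs^{-2}e^{-cG_m}\bigr).$$

(b) Let $a_k=\bigl(\frac12k^2\ell'-k(\log B)'\bigr)/N$. By (10) and Taylor's formula, for $k\le 2m/3$,
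$$a_k=O\Bigl(\frac km(1+ks^4)\Bigr),\qquad \log\frac{\psi_{m-k}}{\lambda^k\psi_m}=a_k+O\Bigl(\frac{k^2}{m^2}(1+ks^4)\Bigr).$$
Using $|e^y-1-y|\le y^2\max(1,e^y)$ and (13), we obtain
$$\frac{\psi_{m-k}}{\psi_m}=\lambda^k(1+a_k)+O\Bigl(\bar\lambda^k\frac{k^2}{m^2}(1+ks^4)^2\Bigr).\tag{14}$$
The total contribution of these errors to $\sum p_k$ is at most
$$Cm^{-2}\sum_{k\ge1}k^{1/2}(1+ks^4)^2e^{-cks^4}=O(\eta_m).$$
The same sum bounds the terms with $k>m/2$ in both $\sum p_k$ and $\sum\pi_k(1+|a_k|)$.

Now $\beta_m=36t^2\bigl(1-\frac8{3m}+O(m^{-2})\bigr)$, and Lemma 4 gives $\sum\pi_ka_k=(1+8D)/(3m)$. Therefore
$$\sum p_k=\Bigl(1-\frac1{3m}\Bigr)\Bigl(1+\frac{1+8D}{3m}-\frac{8D}{3m}\Bigr)+O(\eta_m)=1+O(\eta_m).$$

(c) Since $B(y)\le Cy$ and $\ell$ is increasing,
$$\frac{\psi_i\psi_{m-i}}{\psi_m}\le\frac{Ci}{N^2}\exp\Bigl(-\int_0^i\bigl[\ell(t/2)-\ell(y/N)\bigr]dy\Bigr).$$
The integrand is nonnegative. On $[0,1]$ it is at least $\ell(t/2)-\ell(1)$. For $y\le i/2$ it is at least $\ell(t/2)-\ell(t/4)\ge cs^4$. The exponential is therefore at most $C\lambda e^{-cis^4}$.

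To conclude, use $\psi_{m-1-i}\le C\lambda\psi_{m-i}$, which follows from (13), together with $36\lambda^2/N^2=D/m^2\le s^2/m^2$. ∎

## 3. Asymptotics of $x_m(N)$

### 3.1 Sizes of order $N^{4/5}$

**Lemma 6.** *For all $g,m\ge1$, we have $r(m,g)\le C^g\,g!^{-1/2}\,m^{(5g-3)/2}\lambda_c^{-m}$.*

*Proof.* Let $Y_g(z)=\sum_m r(m,g)\lambda_c^mz^m$ and $E_a=(1-z)^{-a}$. In this proof, $\ll$ denotes coefficientwise domination and primes denote $d/dz$.

The series $R=(1-12\lambda_czY_0)^{-1}$ has nonnegative coefficients. By (8) and (5),
$$R\ll RY_0^2=Y_0'/(4\lambda_c)\ll CE_{1/2}.$$
In (4), drop the factor $3m/(3m-1)$, bound $3m-5$ by $3m$, and iterate the term $12\lambda_czY_0Y_g$. For $g\ge1$ this gives
$$Y_g\ll C\,R\cdot\Bigl(z^2(z^2Y_{g-1})''+z\sum_{h=1}^{g-1}Y_hY_{g-h}\Bigr).$$
In particular $Y_1\ll b_1E_2$ for some constant $b_1$. Since $zE_a\ll E_a$ for $a\ge1$, induction gives $Y_g\ll b_gE_{(5g-1)/2}$, where
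$$b_g=C\Bigl(g^2b_{g-1}+\sum_{h=1}^{g-1}b_hb_{g-h}\Bigr)\qquad(g\ge2).$$
The numbers $b_g/g!^2$ are bounded by the solution of the same recurrence without the factor $g^2$. That solution has an algebraic generating function, so $b_g\le C^gg!^2$.

Finally, $[z^m]E_a\le(m+a)^{a-1}/\Gamma(a)$ for $a\ge1$, and $r(m,g)=0$ unless $g\le m/2$. Stirling's formula completes the proof. ∎

Put $\xi=m^{5/2}/N^2$, and define
$$F(\xi)=\sum_{g\ge0}c_g\xi^g,\qquad F_0(\xi)=\frac\xi{4\pi}e^{\xi^2/480}.$$
We apply Laplace's method to $F$, using (6). The terms peak at $g_0=\xi^2/240$, with variance $2g_0$. So, as $\xi\to\infty$,
$$F(\xi)\sim\frac{\sqrt{15}}{2\pi^{3/2}}\,e^{g_0/2}\sqrt{4\pi g_0}=F_0(\xi).\tag{15}$$
In particular, $(F-c_0)/F_0$ is bounded on $(0,\infty)$.

Fix $K$, put $M=KN^{4/5}$, and let $N\to\infty$. By (11), uniformly for $1\le m\le M$,
$$\psi_m\lambda_c^mm^{3/2}\sim F_0(\xi).$$
On the other hand,
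$$x_m\lambda_c^mm^{3/2}=\sum_g c_{m,g}\,\xi^g,$$
where $c_{m,g}\to c_g$ as $m\to\infty$ by (5), and $c_{m,g}\le C^{g+1}g!^{-1/2}$ by Lemma 6. Dominated convergence gives
$$x_m/\psi_m\sim F(\xi)/F_0(\xi)\quad\text{uniformly for }M/3\le m\le M.\tag{16}$$

It also gives a constant $C_0\ge2$, *independent of $K$*, such that for all $N\ge N_0(K)$,
$$x_m-u_m\le C_0\psi_m\qquad(1\le m\le M).\tag{17}$$
Indeed, for $m$ above a threshold depending on $K$, the ratio $(x_m-u_m)/\psi_m$ is within 1 of $(F-c_0)/F_0$. For each of the finitely many smaller $m$, this ratio tends to $4\pi c_{m,1}\le C$.

### 3.2 All larger sizes

**Proposition 7.** *For each $\delta\in(0,\frac14]$, each sufficiently large $K$, and all $N\ge N_0(K,\delta)$,*
$$|x_m/\psi_m-1|\le2\delta\quad\text{for all }m\ge KN^{4/5}/3.$$
*Moreover, (17) holds for all $m\ge1$.*

*Proof.* Let $Q_m=x_m/\psi_m$, and let $G_*$ be the value of $G_m$ at the real point $m=M/3$. The quantity $G_m$ increases with $m$, and $G_*\to(K/3)^5/16$ as $N\to\infty$.

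Let $C_1$ be an absolute constant, chosen below. Take $K$ and then $N$ so large that:

* $C_1/G_*\le\delta$;
* Lemma 5 applies for all $m\ge M$;
* $|Q_m-1|\le\delta$ for $M/3\le m\le M$, which is possible by (15) and (16).

We prove by induction that
$$|Q_m-1|\le\delta+C_1\Bigl(\frac1{G_*}-\frac1{G_m}\Bigr)\qquad(m\ge M/3).\tag{18}$$
This bound implies $Q_m\le2$, so it also extends (17) to the index $m$.

Let $m>M$. Every index $m-k$ in (7) is at least $m/3$. In (7), write $x_{k-1}=u_{k-1}+(x_{k-1}-u_{k-1})$, and note that $x_0=u_0$. The induction hypothesis, (17) and Lemma 5(b,c) give
$$Q_m=\sum_k\hat p_k\,Q_{m-k}+O(\eta_m),\qquad \hat p_k=p_k\Big/\sum_jp_j,$$
with an absolute implied constant.

Since $s$ increases with $t$, we have $G_{m-k}\le(m-k)s^4$, and so $1/G_{m-k}\ge(1+k/m)/G_m$. By Lemma 5(a),
$$\sum_k\frac{\hat p_k}{G_{m-k}}\ge\frac1{G_m}+\frac{cs^{-2}}{mG_m}=\frac1{G_m}+c\,\eta_m .$$
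Hence $|Q_m-1|$ is at most the right side of (18) plus $(C-cC_1)\eta_m$. Choosing $C_1=C/c$ closes the induction. ∎

Thus $x_m(N)\sim\psi_m(N)$ whenever $N\to\infty$ and $m/N^{4/5}\to\infty$, with no upper restriction on $m$.

## 4. Proof of Theorem 1

### 4.1 Decay away from the real axis

**Proposition 8.** *For all sufficiently large $N$, all $m\ge1$ and all $|\phi|\le\pi/2$,*
$$|x_m(Ne^{i\phi})|\le C\,x_m(N)\,e^{-c\phi^2NS}.$$

*Proof.* Fix $\delta=\frac14$ and a corresponding $K$ in Proposition 7. Then $\frac12\le Q_m\le\frac32$ for $m\ge M/3$. Assume that $N\ge\max(8,2M)$.

Dividing (7) by $x_m$ defines a decreasing Markov chain whose steps carry an integer charge. From position $m$ it takes:

* a *handle step*, of length 2 and charge 1, with probability $\alpha_m\beta_mx_{m-2}/x_m$;
* a *split step*, of length $k$ and charge $h$, with probability $12\alpha_m\varepsilon_k\,r(k-1,h)N^{-2h}x_{m-k}/x_m$.

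By Lemma 5(a,c) and Proposition 7, for $m>M$,
$$\Pr(\text{the step has length }k)\le Ck^{-3/2}e^{-cks^4}.\tag{19}$$
Here we used the identity $s^2m^{-2}k=k^{-3/2}(ks^4)^{5/2}G_m^{-2}$.

Put $\chi_m=x_m(Ne^{i\phi})/x_m(N)$. Start the chain at $m$ and stop it at a stopping time. Let $Z$ be its final position and $H$ its total charge. Iterating (7) gives
$$\chi_m=\mathbb E\bigl[e^{-2i\phi H}\chi_Z\bigr].$$
Suppose that $|\chi_z|\le f_z$ for all possible values $z$ of $Z$. Suppose also that, for some $j$ and $h$, both events $\{Z=j,H=h\}$ and $\{Z=j,H=h+1\}$ have probability at least $\rho$. Since $|1+e^{-2i\phi}|\le2-\phi^2/2$, we get
$$|\chi_m|\le\mathbb E f_Z-\tfrac12\rho\,\phi^2f_j.\tag{20}$$

Let
$$V(m)=N\int_0^{m/N}\min(y^4,1/y)\,dy.$$
By (11) and (12), $V(m)\asymp NS$. Also $V(M)=K^5/5$ is a constant. It therefore suffices to prove that, for a small constant $a>0$,
$$|\chi_m|\le f_m:=\exp\bigl(-a\phi^2(V(m)-V(M))\bigr).$$
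This is trivial for $m\le M$. We proceed by induction, noting that $f_m$ is nonincreasing in $m$.

*Case $M<m\le N$.* Stop after one step. By (13), the handle step has probability at least $cs^2$. The split step of length 2 and charge 0 has probability at least $c$. So (20) applies with $j=m-2$ and $\rho=cs^2$.

Since $V(m)-V(m-k)\le Cks^4$, the bound (19) gives, for small $a$,
$$\frac{\mathbb Ef_Z}{f_m}-1\le C\sum_kk^{-3/2}e^{-cks^4}\bigl(e^{Ca\phi^2ks^4}-1\bigr)\le Ca\phi^2s^2.$$
For small $a$, (20) now gives $|\chi_m|\le f_m$.

*Case $m>N$.* Let $b=2\lceil t\rceil\le m/2$, and stop at the first position that is at most $m-b$. Every step starts from a position $j\in(m/2,m]$, where $s(j/N)\ge c$.

By (14), a handle step from $j$ has probability
$$\frac{Q_{j-2}}{Q_j}\,D(j/N)\bigl(1+O(1/j)\bigr)\ge\frac{Q_{j-2}}{Q_j}\,e^{-C/t}.$$
A step of length 1 has charge 0, and by (13) its probability is at least $(Q_{j-1}/Q_j)\,c/t$. The factors $Q$ telescope along any path.

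The path consisting of $b/2$ handle steps therefore has probability at least $c$. There are $\binom{b/2+1}2\ge t^2/2$ paths with two steps of length 1 and $b/2-1$ handle steps, and each has probability at least $c/t^2$. All these paths end at $m-b$, and the charges of the two kinds differ by 1. So (20) applies with $\rho=c$.

Each position is visited at most once, so (19) shows that the overshoot $J=m-b-Z$ satisfies $\Pr(J=k)\le Ce^{-ck}$. Since $Z\ge m/6$,
$$V(m)-V(Z)\le6(b+J)/t\le C(1+J).$$
Hence $\mathbb Ef_Z/f_m\le1+Ca\phi^2$ for small $a$, and (20) again gives $|\chi_m|\le f_m$. ∎

### 4.2 Bounded weights

By (12) and Stirling's formula, as $m\to\infty$ with $N$ bounded above,
$$N^{m+1}\psi_m\sim\frac{6^m\Gamma(m)}{2\pi}\,(6m)^N\,\frac{\Gamma^*(N)}{\Gamma(N)}.\tag{21}$$
For complex $\nu$ and $m\ge1$, define
$$z_m(\nu)=\frac1{6^m\Gamma(m)}\sum_g r(m,g)\,\nu^{m+1-2g}.$$

**Proposition 9.** *Uniformly for $\nu$ in any bounded set,*
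$$z_m(\nu)+z_{m-1}(\nu)=\frac{(6m)^\nu}{\pi\Gamma(\nu)}+O(m^{|\nu|-1/4}).$$

*Proof.* In this proof, constants may depend on the bounded set. Proposition 7 and (21), applied with one large fixed $N$, give $|z_m|\le Cm^N$. By (4),
$$z_m=\alpha_m\Biggl(\frac{3m-5}{3m-6}z_{m-2}+\frac{2\nu}{m-1}z_{m-1}+\frac1{(m-1)(m-2)}\sum_{\substack{i+j=m-1\\ i,j\ge1}}\frac{z_iz_j}{\binom{m-3}{i-1}}\Biggr).$$
For $i\le j$ the binomial coefficient is at least $2^{i-1}$. Applying the polynomial bound to the factor with the smaller index gives
$$z_m=z_{m-2}+\frac{2\nu}mz_{m-1}+O\Bigl(m^{-2}\max_{j<m}|z_j|\Bigr).$$

Let $Z_m^\pm=z_m\pm z_{m-1}$, and let $W_m$ be the maximum of all $|Z_j^\pm|$ with $2\le j\le m$. Using the last formula at $m$ and at $m-1$, we get
$$Z_m^\pm=\Bigl(1\pm\frac{2\nu}m\Bigr)Z_{m-2}^\pm+O(m^{-2}W_{m-2}).\tag{22}$$
Put $a=\operatorname{Re}\nu$. Then $W_m\le\bigl(1+2|a|/m+O(m^{-2})\bigr)W_{m-2}$, so $W_m=O(m^{|a|})$.

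If $a\le-\frac14$, then $|1+2\nu/m|\le1+O(m^{-2})$. Summing (22) gives
$$Z_m^+=O(1+m^{|a|-1/2})=O(m^{|\nu|-1/4}).$$
The claimed main term is $O(1)$ in this case, so the proposition holds.

If $a>-\frac14$, then (22) gives
$$m^{-\nu}Z_m^+-(m-2)^{-\nu}Z_{m-2}^+=O(m^{-3/2}).$$
Along each parity class of $m$ we therefore have $m^{-\nu}Z_m^+=I(\nu)+O(m^{-1/2})$, where $I$ is analytic on $\operatorname{Re}\nu>-\frac14$. It suffices to identify $I$ on the real interval $(0,1)$.

Let $0<\nu<1$. Consider a uniform gluing of $2n$ numbered triangles, with $\mathbf v$ vertices. Then
$$\sum_g\tau(n,g)\nu^{n+2-2g}=\frac{6n\,(6n-1)!!}{3^{2n}(2n)!}\;\mathbb E[\nu^{\mathbf v};\text{connected}].$$
The prefactor is asymptotic to $\frac3\pi6^nn!$. Write $(\nu)_k$ for the rising factorial. By (III), the expectation equals
$$\frac{(\nu)_{6n}\pm(-\nu)_{6n}}{(6n)!}+O(1/n)\sim\frac{(6n)^{\nu-1}}{\Gamma(\nu)}.$$
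Hence $z_m(\nu)\sim(6m)^\nu/(2\pi\Gamma(\nu))$, and $I(\nu)=6^\nu/(\pi\Gamma(\nu))$ for both parities. ∎

### 4.3 Extracting the coefficients

Let $m=n+1$. The parameters of Theorem 1 satisfy
$$m=Nt,\qquad v=NL,\qquad 2g-1=NA.$$
With $\sigma^2=NS$, formula (1) reads
$$r(m,g)\sim\frac{\gamma_g}{\Gamma^*(N)\Gamma^*(v)}\cdot\frac{2N^{2g}\psi_m}{\sigma\sqrt{2\pi}}.\tag{23}$$
Every sequence of pairs $(n,g)$ with $n\to\infty$ has a subsequence of one of the following three kinds. Proving (23) for each kind therefore proves it uniformly.

**Case 1: $g$ is constant.** Here $t\to0$ and $N,v\to\infty$. By (11),
$$\xi^2\to120(2g-1),\qquad \sigma^2\sim\xi^2/30,\qquad \psi_m\sim\lambda_c^{-m}m^{-3/2}F_0(\xi).$$
Also $N^{2g}=m^{5g/2}\xi^{-g}$. By the definition of $\gamma_g$, the right side of (23) is asymptotic to $c_gm^{(5g-3)/2}\lambda_c^{-m}$. So (23) is (5).

**Case 2: $g\to\infty$ and $N\to\infty$.** Since $A\le Ct^5$, we have $m^5/N^4\ge cg\to\infty$. Also $v\ge\sigma^2\ge c\min(g,N)\to\infty$. The first factor in (23) therefore tends to 1.

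Let $\mathbf g$ be the random variable with $\Pr(\mathbf g=h)=r(m,h)N^{-2h}/x_m(N)$. Put $\Theta(y)=Ne^y\Phi(te^{-y})$. By §2.2,
$$\Theta'(0)=-(2g-1),\qquad \Theta''(0)=\sigma^2,\qquad \Theta'''=O(\Theta'').$$
For fixed real $w$ and $y=w/\sigma$, Proposition 7 gives
$$\mathbb E\,e^{-2y(\mathbf g-g)}=e^{2gy}\,\frac{x_m(Ne^y)}{x_m(N)}\sim e^{\Theta(y)-\Theta(0)-y\Theta'(0)}\longrightarrow e^{w^2/2}.$$
So $2(\mathbf g-g)/\sigma$ converges in law to a standard normal variable. By Fourier inversion,
$$\Pr(\mathbf g=g)=\frac1{\pi\sigma}\int_{-\pi\sigma/2}^{\pi\sigma/2}\mathbb E\,e^{-2iw(\mathbf g-g)/\sigma}\,dw.$$
The integrand tends to $e^{-w^2/2}$, and Proposition 8 bounds its modulus by $Ce^{-cw^2}$. Hence $\Pr(\mathbf g=g)\sim2/(\sigma\sqrt{2\pi})$. Together with $x_m\sim\psi_m$, this proves (23).

**Case 3: $N$ is bounded.** Put $\Lambda=\log6m$. By (12), $L=\Lambda-\log N+o(1)$. Since $N=v/L\ge1/L$, it follows that
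$$\Lambda-L=O(\log\log m),\qquad v=O(\Lambda).$$
In particular $g\to\infty$, so $\gamma_g\to1$.

By parity, $z_{m-1}$ has no term in $\nu^v$. Apply Cauchy's formula to Proposition 9 on the circle $|\nu|=v/\Lambda$. This gives
$$\frac{r(m,g)}{6^m\Gamma(m)}=\frac1\pi[\nu^{v-1}]\frac{e^{\Lambda\nu}}{\Gamma(1+\nu)}+O\bigl(m^{-1/4}(e\Lambda/v)^v\bigr).$$
For an entire function $f=\sum f_j\nu^j$ and $k=O(\Lambda)$, dominated convergence gives Selberg's estimate
$$[\nu^k]\,e^{\Lambda\nu}f(\nu)=\frac{\Lambda^k}{k!}\sum_jf_j\frac{k(k-1)\cdots(k-j+1)}{\Lambda^j}=\frac{\Lambda^k}{k!}\bigl(f(k/\Lambda)+o(1)\bigr).$$
Since $(v-1)/\Lambda=N+o(1)$, we obtain
$$r(m,g)\sim\frac{6^m\Gamma(m)}\pi\cdot\frac{\Lambda^{v-1}}{(v-1)!\,\Gamma(1+N)}.$$

By (21) and $\sigma^2\sim v$, the right side of (23) is asymptotic to the same expression with $\Lambda^{v-1}$ replaced by $e^{N(\Lambda-L)}L^{v-1}$. Since $v=NL$,
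$$e^{N(\Lambda-L)}(L/\Lambda)^{v}=\exp O\bigl(N(\Lambda-L)^2/L\bigr)\to1,$$
and also $L/\Lambda\to1$. This proves (23), and hence (1).

**Derivation of (2).** Let $\Xi(m,y)$ be the critical value, with respect to $N$, of $y\log N+N\Phi(m/N)$. Then
$$(N/e)^{2g-1}\lambda^{-n-1}=e^{\Xi(n+1,\,2g-1)},\qquad \partial_m\Xi=\ell,\qquad \partial_y\Xi=\log N.$$
When $g/n$ stays in a compact subset of $(0,\frac12)$, it follows that
$$\Xi(n+1,2g-1)=\Xi(n,2g)+\ell-\log N+o(1).$$
Substituting this in (1) gives (2). ∎

## 5. Proof of Theorem 2

The notation of this section is independent of §§2–4. We encode a triangulation by a labelled one-face map, and then by a labelled tree with a permutation of its vertices. The permutation connects only vertices with the same label. The whole structure, including its genus, can therefore be generated one label at a time.

### 5.1 From triangulations to mobiles

A *mobile* is a one-face map with black and white vertices, and with integer heights that satisfy these conditions:

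* Edges have odd heights, and white vertices have even heights.
* The height of an edge differs by 1 from that of each white endpoint.
* Each black vertex has degree 3, and its incident edges all have the same height.

Heights are taken up to a common even shift. The *size* of a mobile is the number of black vertices plus the sum of the degrees of the white vertices.

The next lemma is a case of the Bouttier–Di Francesco–Guitter bijection [BDG], which Chapuy extended to higher genus [Ch]. We include a proof. A triangulation is *pointed* if it has a distinguished vertex. A *dart* is an oriented edge.

**Lemma 10.** *Pointed triangulations of genus $g$ with $2n$ faces correspond bijectively to mobiles of genus $g$ and size $2n$. The darts of the mobile are the darts of the triangulation whose endpoints are equidistant from the distinguished vertex. The mobile has $E$ edges, with $n\le E\le 3n$, and the triangulation can be recovered in $O(n)$ operations.*

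*Proof.* Let $\varphi$ be the permutation sending each side of a triangle to the next side. A gluing is a fixed-point-free involution $\alpha$ of the sides, and its vertices are the cycles of $\sigma=\varphi\alpha$.

Give each dart an integer label, thought of as the label of its origin, so that labels change by at most 1 under $\varphi$. Call a dart *up*, *flat* or *down* according to this change. A triangle either has three flat darts or has one dart of each kind. Let $D_i$ be the set of down darts labelled $i$, and $U_i$ the set of up darts labelled $i-1$. Then $|U_i|=|D_i|$.

The labels are constant on vertices exactly when $\alpha$ matches flat darts with equal labels and matches each $D_i$ with $U_i$. For such a gluing and $u\in U_i$, let $\pi(u)$ be the first down dart in the sequence $\varphi u,\sigma\varphi u,\sigma^2\varphi u,\dots$. Then $\rho=\pi\alpha$ sends each down dart to the next down dart around its vertex.

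*Reconstruction.* Any matching of the flat darts by label, together with any permutations $\rho$ of the sets $D_i$, comes from exactly one gluing. To see this, work downwards in $i$, and suppose that $\alpha$ is known on $U_{i+1}$. Then $\sigma$ is known and injective on the darts labelled $i$ outside $D_i$, and its image avoids $\varphi U_i$. So the trajectories starting in $\varphi U_i$ are disjoint and end in $D_i$. They determine a bijection $\pi:U_i\to D_i$, and we must set $\alpha=\pi^{-1}\rho$ on $D_i$. This takes linear time overall.

*Local minima.* Define a permutation $\omega$ to be $\varphi\alpha$ on flat darts, $\varphi$ on up darts, and $\varphi\rho^{-1}$ on down darts. We claim that the $\omega$-orbit of $u\in U_i$ first returns to label $i-1$ at $\sigma u$.

Again use downward induction. The orbit moves to $\varphi u$. Its successive visits to label $i$ then follow $\sigma$ until they reach $\pi(u)$. The next dart is $\varphi\rho^{-1}\pi(u)=\varphi\alpha u$, as claimed.

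It follows that taking the darts of lowest label gives a bijection from the cycles of $\omega$ to the vertices without a down dart. So $\omega$ has one cycle exactly when there is one such vertex. This happens exactly when the gluing is connected and the labels are, up to a shift, the distances from that vertex.

*The mobile.* Form a map on the flat darts, with edge involution $\alpha$. Each flat triangle gives a black vertex, with rotation $\varphi$. Each cycle of $\rho^{-1}$ gives a white vertex, after each down dart is replaced by the flat dart of its triangle. The face permutation of this map is the first-return map of $\omega$ to the flat darts, and every cycle of $\omega$ contains a flat dart. So this map has one face exactly when $\omega$ has one cycle.

Give an edge labelled $i$ the height $2i+1$, and a white vertex labelled $i$ the height $2i$. A flat dart labelled $i$ can lie in two kinds of non-flat triangle, with down dart labelled $i$ or $i+1$. These are precisely the two allowed height differences, so the mobile encodes all the data.

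If there are $b\le2n$ black vertices, then $E=n+b$, and there are $v-1$ white vertices. The Euler characteristic of the mobile is $(v-1+b)-(n+b)+1=v-n$, which is that of the triangulation. ∎

It now suffices to sample a uniform rooted mobile. Accept it with probability $n/E\ge\frac13$, and otherwise start again. Build the triangulation, root it at a uniform dart, and forget the distinguished vertex. The acceptance step cancels the bias from the $2E$ possible roots of the mobile. The number of vertices is fixed, so the output is uniform.

### 5.2 From mobiles to trees

Consider a rooted plane tree with $E$ edges, together with a permutation of its vertices whose cycles all have odd length. The *genus* of this pair is $\frac12\sum(\text{length}-1)$, summed over the cycles. Its *underlying graph* is obtained by merging the vertices of each cycle. We use the following result.

**Theorem** (Chapuy, Féray and Fusy [CFF, Theorem 5 and the stochastic formulation following it]). *There is a randomized procedure, of cost $O(gE)$, which takes such a pair of genus $g$ with a sign on each cycle and returns a rooted one-face map of genus $g$ with the same underlying graph. For each map, the probabilities of obtaining it, summed over all inputs, total $2^{E+1}$.*

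A pair has $E+1-2g$ cycles. If the signs are chosen uniformly at random, the total over unsigned pairs is therefore $4^g$, which does not depend on $E$.

The colours and heights of a mobile are constrained only through its underlying graph. The procedure works by merging vertices, so colours and heights can be carried along. It therefore suffices to sample uniformly a *decorated tree*: a pair of genus $g$ as above, with mobile colours and heights of size $2n$ on its underlying graph.

Because all cycles have odd length, a decorated tree has the following form.

* A black vertex either has degree 3 and is fixed by the permutation, or is a leaf.
* The black leaves are arranged in 3-cycles, and the three edges belonging to a cycle have the same height.
* The white vertices of each height carry an arbitrary permutation with odd cycles.

### 5.3 Generating decorated trees by height

Decomposing labelled trees by height is familiar from work on vertical profiles [BC]. Here we also keep track of the permutation.

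Normalize the root edge to height 1 and cut it at its midpoint, which gives two planted trees. Call an incidence between an edge and a white vertex a *link*. Cutting all links divides the two trees into *nodes* of two kinds.

* A *white node* is a white vertex with an ordered list of child links, each directed up or down.
* A *black node* is a planted full binary tree, possibly a single edge, all of whose edges have the same height. Each of its leaves is an up link, a down link or a black leaf.

A *layer* is an ordered list of $w\ge1$ nodes of one height, together with the permutation at that height. Suppose that it has $a$ up links, $u$ down links and genus $j$. The numbers of white and of black layers are
$$\Lambda_\circ(w,a,u,j)=\frac{(w-1+a+u)!}{(w-1)!\,a!\,u!}\;o(w,j),$$
$$\Lambda_\bullet(w,a,u,j)=\frac w{2p-w}\binom{2p-w}p\frac{p!}{a!\,u!\,3^j\,j!},\qquad p=a+u+3j,$$
where $\Lambda_\bullet=0$ if $p<w$.

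In the first formula, $o(w,j)$ counts the permutations of $w$ points with $w-2j$ cycles, all odd. It satisfies
$$o(w,j)=o(w-1,j)+(w-1)(w-2)\,o(w-2,j-1).$$
In the second formula, $\frac w{2p-w}\binom{2p-w}p$ counts the forests of $w$ full binary trees with $p$ leaves. The last factor assigns the kinds of the leaves and forms the 3-cycles.

The contribution of the layer to the size is
$$z_\circ=a+u,\qquad z_\bullet=a+u+(p-w)+j.$$
A uniform layer with given parameters can be drawn in $O(n)$ operations, using uniform words, the cycle lemma and the recurrence for $o$.

For $\epsilon\in\{\circ,\bullet\}$, let $F_\epsilon(d,u,T,k)$ count the ordered forests of $d$ trees of nodes, equipped with their permutations, such that:

* the roots lie at one given height, of colour $\epsilon$, and no node is lower;
* the nodes at that height have $u$ down links in total, which are left unattached;
* the total size is $T$ and the total genus is $k$.

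For $d=0$, the value is 1 if $u=T=k=0$, and 0 otherwise.

**Lemma 11.** *For $d\ge1$, with $\bar\epsilon$ the other colour and $w=d+u'$,*
$$F_\epsilon(d,u,T,k)=\sum_{a,u',j}\frac dw\,\Lambda_\epsilon(w,a,u,j)\,F_{\bar\epsilon}(a,u',T-z_\epsilon,k-j).\tag{24}$$

*Proof.* Take a layer of $w$ nodes with $a$ up links. Take also a forest of $a$ trees rooted one level higher, with $u'$ unattached down links. Attach these trees, in order, to the up links of the layer. The result is a list of $w$ *blocks*, each consisting of a bottom node and the trees attached to it. Call the $u'=w-d$ unattached links of the upper forest the *slots* of these blocks. The set of all such lists is invariant under cyclic rotation, with the permutations carried along.

Conversely, take a forest counted on the left of (24), and cut every link from a parent to a child at the bottom height. This gives a plane forest of blocks with $d$ trees. Listing the blocks in preorder is a bijection onto those lists whose sequence of slot counts is the preorder degree sequence of a forest with $d$ trees.

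By the cycle lemma, exactly $d$ of the $w$ rotations of any list have this property. This proves (24). It also shows that a uniformly chosen valid rotation of a uniform list gives a uniform forest with the given parameters. ∎

Apply the same argument at height 1, attaching one forest above and one reflected forest below. The number of decorated trees is then
$$\sum\frac2w\,\Lambda_\bullet(w,a,a',j)\,F_\circ(a,u,T,k)\,F_\circ(a',u',T',k'),\tag{25}$$
where $w=2+u+u'$, $\ T+T'+z_\bullet=2n$ and $k+k'+j=g$.

Recurrence (24) terminates, because either $a=0$ or the size decreases. All indices are $O(n)$, and all numbers have $O(n\log n)$ bits. There are $O(n^4)$ values of $F$, each a sum of $O(n^3)$ terms. The sum (25) has $O(n^7)$ terms for the prescribed $g$. We precompute all the partial sums.

To sample, choose a term of (25) with probability proportional to its value, by binary search. Then choose terms of (24) recursively in the same way. Draw the layers uniformly, and assemble them using uniform valid rotations. There are $O(n)$ layers, each costing $O(n)$ operations. The steps in §5.2 and §5.1 cost $O(n^2)$ more, and the expected number of attempts is at most 3. This proves Theorem 2. ∎

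## 6. Proof of Theorem 3

The reduction is a version of the silhouette reduction of [BNW]. We use it in a form that visibly preserves the genus and the number of ends.

Write $\mathrm{PSL}_2(\mathbb Z)=\langle a,b\mid a^2=b^3=1\rangle$. Recall from [BNW, §2] that finitely generated subgroups correspond bijectively to their rooted Stallings graphs. Such a graph is *cyclically reduced* if every vertex meets both an $a$-edge and a $b$-edge. We turn a cyclically reduced graph into a map as follows.

* A $b$-triangle becomes a trivalent vertex.
* An isolated $b$-edge becomes a bivalent vertex whose two darts are ordered.
* A $b$-loop becomes a leaf of kind 3.
* An $a$-edge becomes an edge. In the case of an $a$-loop, this edge ends at a new leaf of kind 2.

The Bass–Serre tree embeds equivariantly in $\mathbb H$ as a spine, and its quotient by $H$ is this map with trees attached. So $H\backslash\mathbb H$ is homeomorphic to the interior of the thickened map, with cone points at the leaves. The map therefore has genus $g$, has $h$ faces, and has $e_i$ leaves of kind $i$.

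Put $n=2g-2+h$, and let $\kappa$ be the number of bivalent vertices. Euler's formula gives
$$d=6n+3e_2+4e_3+2\kappa.$$
The index is finite exactly when the graph is cyclically reduced and $\kappa=0$.

Number the leaves, with those of kind 2 first, and number the bivalent vertices. Erase the bivalent vertices in reverse order. Then delete the leaves in reverse order, smoothing the neighbouring vertex each time. These moves preserve $g$ and $h$.

If $n\ge1$, the process ends at a cubic map with $2n$ vertices, which is the dual of a triangulation. Otherwise we stop at the minimal numbered map, which has no nontrivial automorphism:

* for $n=-1$, a single edge;
* for $n=0$ with at least one leaf, a loop with a pendant edge;
* for $n=0$ with no leaf, a loop through one bivalent vertex.

Each inverse move is specified by the choice of one dart. Inserting a leaf adds four darts, and inserting a bivalent vertex adds two.

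Give each map the mass $1/|\mathrm{Aut}|$. An insertion multiplies the total mass by the current number of darts, which depends only on the parameters. The cubic maps have total mass $\tau(n,g)/(6n)$. Fix $d,g,h$ and put $e=e_2+e_3$. For $n\ge1$, the unnumbered maps therefore have total mass
$$w(e_2,e_3)=\frac{\tau(n,g)}{6n\,e_2!\,e_3!\,\kappa!}\prod_{j=0}^{e-1}(6n+4j)\prod_{j=0}^{\kappa-1}(6n+4e+2j).$$
This is understood to be zero unless $\kappa$ is a nonnegative integer. For $n\le0$, the corresponding product starts from the minimal map, with mass 1.

To sample a map with probability proportional to its mass, start from the cubic map supplied by Theorem 2, or from the minimal map. Then perform the insertions at uniformly chosen darts.

Size 1 is trivial, so let $d\ge2$. As observed in [BNW, §4.1], a Stallings graph arises in exactly one of two ways. Either a cyclically reduced graph is rooted at any vertex, or it is rooted at a vertex carrying a loop and that loop is deleted. Deleting the loop removes one cone point and preserves $g$ and $h$. Automorphisms act freely on the vertices, so the number of subgroups of size $d$ and type $(g,h,e_2,e_3)$ is
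$$d\,w(e_2,e_3)+(e_2+1)\,w(e_2+1,e_3)+(e_3+1)\,w(e_2,e_3+1).$$
The value $\tau(n,g)$ is computed from (4) within the precomputation bound.

To sample a subgroup, choose one of the three terms with probability proportional to its value. Sample the corresponding map, and choose the root vertex or the deleted loop uniformly. Since $n=O(d)$, the complexity bounds follow from Theorem 2.

When $d=6n+3e_2+4e_3$, only the first term is nonzero, and it equals (3). ∎
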